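# Feedback beats the silver rate but cannot replace momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gradient descent with predetermined stepsizes has optimal worst-case rate $n^{-\log_2(1+\sqrt2)}=n^{-1.2715\ldots}$ on smooth convex functions. We show that this barrier does not hold for adaptive or random stepsizes. An event-triggered rule, driven by a performance residual, achieves $O(n^{-1.273})$. A random schedule drawn in advance achieves the same rate in expectation. Conversely, no deterministic adaptive rule with nonnegative stepsizes has an exponent above $5/3$. The optimal exponent for adaptive stepsizes therefore lies strictly between the silver exponent and Nesterov's exponent $2$.

## 1. Introduction

Let $f:\mathbb R^d\to\mathbb R$ be convex and $L$-smooth, with minimizer $x_*$ and minimum $f_*$. Gradient descent is
$$x_{k+1}=x_k-h_k\nabla f(x_k),\qquad h_k\ge0 .$$
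An *adaptive rule* chooses $h_k$ as any deterministic function of $(x_j,f(x_j),\nabla f(x_j))_{j\le k}$ and the problem parameters. These are the horizon $n$, the constant $L$, a bound $R\ge\|x_0-x_*\|$ and, if there is one, the strong convexity constant $\mu$. Put $\kappa=L/\mu$. The dimension is unrestricted.

### Previous results

Let $p=\log_2(1+\sqrt2)$.

- **Predetermined steps.** Altschuler and Parrilo [2] obtained error $O(LR^2n^{-p})$, and complexity $O(\kappa^{1/p}\log(1/\delta))$ for relative accuracy $\delta$, where $1/p=0.7864\ldots$. The constants were improved in [5, 6]. After lower bounds by Ma and Chen [7], Ye and Liu [8] and others, Jeong and Hong [9] proved both rates optimal up to constants.
- **Random steps.** These give full acceleration on separable functions [3]. For general convex functions, Table 1 of [3] lists it as "unknown if randomness helps".
- **Adaptive steps.** The optimality conjecture as stated in [4], and its proof [9], exclude adaptive rules. To my knowledge, the best upper bound was the silver rate. The best lower bound valid for all rules was the general first-order bound $\Omega(n^{-2})$ [10], which momentum attains [11].

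It was thus open whether adaptivity or randomness improves the exponent at all, and whether adaptivity can match momentum.

### New results

**Theorem 1 (adaptivity helps).** For every $n>200$, an explicit adaptive rule guarantees
$$f(x_n)-f_*\le LR^2\,(200/n)^{1.273}.$$

**Theorem 2 (randomness helps).** For every $n>200$, there is an explicit distribution on schedules, depending only on $n$ and $L$, such that for all $f$ and $x_0$,
$$\mathbb E f(x_n)-f_*\le L\|x_0-x_*\|^2\,(200/n)^{1.273}.$$

For strongly convex $f$, restarting either method gives complexity $O(\kappa^{0.7856}\log(1/\delta))$.

**Theorem 3 (adaptivity cannot match momentum).** For each $\alpha\in(0,3/5)$ there are $C,\mu_0>0$ with the following property. For every $n$, every $\mu\in(0,\mu_0]$ and every adaptive rule on $\mathbb R^{n+2}$, there are a $1$-smooth, $\mu$-strongly convex $f$ and a start with $\|x_0-x_*\|=1$ such that
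$$\|x_k-x_*\|^2\ge\exp(-Ck\mu^\alpha)\qquad(0\le k\le n).$$

So $\Omega(\kappa^\alpha\log(1/\delta))$ steps are necessary. Taking $\mu=\min(\mu_0,n^{-1/\alpha})$ gives $\min_{k\le n}f(x_k)-f_*=\Omega(n^{-1/\alpha})$. This covers, for example, Polyak and Barzilai–Borwein steps. Together, Theorems 1 and 3 place the optimal adaptive exponent in $[1.273,\,5/3]$.

### The idea

Gradient descent is a sample-and-hold implementation of gradient flow, with stepsizes as inter-event times. In performance-barrier triggering, Ong and Cortés [1] drop the requirement that a certificate decrease monotonically. They measure its *residual* against a prescribed performance and use the residual to avoid updates.

We apply this idea with a price $\theta$ for each gradient evaluation. Each block of steps must end with
$$\text{residual}\ \ge\ \theta\cdot(\text{evaluations used}-\text{evaluations budgeted}).$$
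A short correction phase is triggered only if its certified gain in residual pays for it.

The recursive joining of blocks comes from [2, 5, 6]. The trigger is analysed by the method of conditional expectations. Observed slack has also been used to tune momentum methods [13]. Theorem 3 uses a separate construction, a resisting oracle in the sense of [10].

We use one cited result.

**Interpolation theorem [12].** Finitely many triples $(x_i,g_i,f_i)$ are points, gradients and values of an $L$-smooth convex function if and only if, for all $i,j$,
$$f_i-f_j-\langle g_j,x_i-x_j\rangle\ge\|g_i-g_j\|^2/(2L).\tag{1}$$

By rescaling, we take $L=1$ from now on.

## 2. The performance residual

Write $f_k=f(x_k)$, $g_k=\nabla f(x_k)$, and
$$q_k=\|g_k\|^2,\quad y_k=x_k-g_k,\quad F_k=f_k-\tfrac12q_k,\quad \ell_k(v)=F_k+\langle g_k,v-y_k\rangle .$$
Inequality (1) says that $\ell_k(y_j)\le F_j$ and $\ell_k(x_*)\le f_*$.

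The *time* of index $k$ is $s_k=1+\sum_{i<k}h_i$. Consider the path $x(t)$, $0\le t\le s_k$, starting at $x_0$. It has velocity $-g_i$ for duration $h_i$, for each $i<k$ in turn, and then velocity $-g_k$ for duration $1$. It ends at $y_k$. Integrating the current function $\ell_i(x(t))$ along it gives
$$I_k=\sum_{i<k}h_i\Big(f_i+\tfrac{1-h_i}2q_i\Big)+f_k .$$

For a polynomial $Q$ of degree at most two, define
$$V_Q(k)=Q''I_k-Q'(s_k)F_k-Q(s_k)q_k,\qquad V_Q[i,j]=V_Q(j)-V_Q(i).$$
These quantities are observable and linear in $Q$. The **residual** is
$$S_k=V_{t^2}(k)=2I_k-2s_kF_k-s_k^2q_k .$$

**Lemma 4.**

(a) $2s_k(f_k-f_*)\le\|x_0-x_*\|^2-S_k$.

(b) If $i<j$, $h_i\ge1$ and $P(t)=(t-s_i)(t-s_j)$, then $V_P[i,j]\le0$.

(c) Let $i<j$, $h_i\ge1$ and $c=s_i+h_i-1$. Then $V_{(t-c)^2}[i,j]$ is the residual of $x_{i+1},\dots,x_j$, regarded as a trajectory started at $x_{i+1}$.

(d) After $M$ steps of constant size $h\in(0,1]$, we have $S_M\ge0$.

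*Proof.* For any fixed $v$, along the path,
$$\ell_i(x(t))=\ell_i(v)-\tfrac12\tfrac{d}{dt}\|x(t)-v\|^2 .\tag{2}$$

(a) Taking $v=x_*$ gives $2I_k\le2s_kf_*+\|x_0-x_*\|^2$. Hence
$$S_k\le\|x_0-x_*\|^2-2s_k(f_k-f_*)-s_k(s_k-1)q_k .$$

(b) Since $h_i\ge1$, the path to $y_j$ passes through $y_i$ at time $s_i$. Integrate (2) over $[s_i,s_j]$, once with $v=y_i$ and once with $v=y_j$, and add. The squared distances cancel, leaving
$$2(I_j-I_i)\le(s_j-s_i)(F_i+F_j),$$
which is the claim.

(c) Put $w=h_i-1$ and $b=s_j-c$. The subtrajectory has time $b$ and integral $I_j-I_i-wF_i+\frac12w^2q_i$. Its residual is therefore
$$2(I_j-I_i)-2wF_i+w^2q_i-2bF_j-b^2q_j=V_{(t-c)^2}[i,j].$$

(d) Cocoercivity and $h\le1$ give $\langle g_i,g_{i+1}\rangle\ge q_{i+1}$. So $q_i$ is nonincreasing, and convexity gives $f_i-f_{i+1}\ge hq_M$. Therefore
$$\begin{aligned}S_M&=\sum_{i<M}h\big(2(f_i-f_M)+(1-h)q_i\big)-s_M(s_M-1)q_M\\&\ge\big(h^2M(M+1)+Mh(1-h)-Mh(1+Mh)\big)q_M=0.\qquad\square\end{aligned}$$

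**Lemma 5.** Let $e>s_i$, and let the quadratic $Q$ be positive on $[s_i,e]$. Set
$$b=\frac{e-s_i}{1+\sqrt{Q(s_i)/Q(e)}},\qquad W=\frac{Q(e)}{b^2}.\tag{3}$$
Take the step $h_i=1+e-b-s_i$, followed by a trajectory with time $b$ and residual $S'$, ending at index $j$. Then $s_j=e$ and $V_Q[i,j]\ge WS'$.

*Proof.* Let $c=e-b\in(s_i,e)$. Then $s_j=c+b=e$. The polynomial $W(t-c)^2$ agrees with $Q$ at $s_i$ and $e$, and is smaller than $Q$ at $c$. So it equals $Q+\eta(t-s_i)(t-e)$ for some $\eta>0$. Apply Lemma 4(b) and (c). $\square$

For $Q=t^2$ this is the joining operation of [5, 6]. Allowing other quadratics lets us interrupt a join and, if necessary, repair it.

## 3. The event-triggered method

Put $\tau=1/1.273$, and define the budget $T(H)=100H^\tau$.

For $H>1$ and $\theta>0$, we define a procedure **Block**$(H,\theta)$ that produces a trajectory with time exactly $H$. Each call measures $s$, $I$ and $V$ from its own first point. The auxiliary operation **Move**$(Q,e)$ takes the step of Lemma 5 and then calls Block$(b,\theta/W)$.

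If $H\le100$, Block takes $99$ steps of size $(H-1)/99$.

Otherwise, set $a=0.18H$, $e=0.42H$, $P(t)=(t-a)(t-e)$, and
$$Q_1=t^2+\tfrac{21}4P=\tfrac{25}4(t-0.252H)^2,\qquad Q_2=t^2+\tfrac{175}4P .$$
Block then proceeds as follows.

1. Call Block$(a,\theta)$. Let $i$ be its last index.
2. Take a step of size $1+0.072H$ and call Block$(0.153H,\,4\theta/25)$. Let $j$ be its last index, so $s_j=0.405H$.
3. Compute $Y=V_P[i,j]$ and test the **trigger**
$$\tfrac{175}4\,Y>\theta\big(T(b_2H)+T(b_3H)-T(b_1H)\big).\tag{4}$$
   - If (4) fails, *skip*: do Move$(t^2,H)$.
   - If (4) holds, *correct*: do Move$(Q_2,e)$, then Move$(t^2,H)$.

Here $b_1H,b_2H,b_3H$ are the lengths $b$ of the three Moves, in the order listed.

The polynomial $Q_2$ increases on $[0.405H,e]$ from $0.01636875H^2$ to $0.1764H^2$. So it is positive there, and (3) gives
$$b_1=\tfrac{119}{281},\qquad 0.0114<b_2<0.0115,\qquad b_3=\tfrac{29}{71}.$$
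Every recursive call has length between $1$ and $0.43H$, so the procedure is well defined and terminates.

The improved exponent comes from the inequality
$$0.18^\tau+0.153^\tau+0.88\,b_1^\tau+0.12\,(b_2^\tau+b_3^\tau)<1.\tag{5}$$
Indeed, the five powers are at most $0.26001$, $0.22885$, $0.50918$, $0.02997$ and $0.49492$. The left side is thus below $0.99993$.

**Proposition 6.** Let $S$ be the final residual of Block$(H,\theta)$. Let $N$ be its number of iterates, including the first. Then
$$S\ge\theta\,(N-T(H)).\tag{6}$$
If every trigger is replaced by an independent coin that chooses *correct* with probability $0.12$, then $\mathbb ES\ge0$ and $\mathbb EN\le T(H)$.

*Proof.* We use induction on the recursion depth. For $H\le100$, both claims follow from Lemma 4(d) and $N=100$.

Let $H>100$. Let $S^{(1)},S^{(2)}$ and $N_1,N_2$ be the residuals and counts of the calls in steps 1 and 2. Let $N_3$ be the total count in step 3, so $N=N_1+N_2+N_3$. Put $Z=S^{(1)}+V_{t^2}[i,j]$. By Lemma 4(c) applied to $Q_1$,
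$$Z+\tfrac{21}4Y=S^{(1)}+\tfrac{25}4S^{(2)}.\tag{7}$$

If we skip, Lemma 5 and induction give
$$S-\theta N_3\ge Z-\theta T(b_1H).\tag{8}$$

If we correct, let $k$ be the index reached at time $e$. Lemma 4(b) gives $V_P[i,k]\le0$, so
$$V_{t^2}[i,k]\ge V_{Q_2}[i,k]=V_{t^2}[i,j]+\tfrac{175}4Y+V_{Q_2}[j,k].$$
Lemma 5 and induction, applied to both Moves, now give
$$S-\theta N_3\ge Z+\tfrac{175}4Y-\theta\big(T(b_2H)+T(b_3H)\big).\tag{9}$$

The trigger selects the larger of the right sides of (8) and (9). This is at least their average with weights $0.88$ and $0.12$. Since $0.12\cdot\frac{175}4=\frac{21}4$, identity (7) shows that
$$S-\theta N_3\ge S^{(1)}+\tfrac{25}4S^{(2)}-\theta\big(0.88\,T(b_1H)+0.12\,(T(b_2H)+T(b_3H))\big).$$
By induction,
$$S^{(1)}\ge\theta(N_1-T(0.18H)),\qquad \tfrac{25}4S^{(2)}\ge\theta(N_2-T(0.153H)).$$
Now (5) yields (6).

In the random version, induction shows that each subcall has nonnegative expected residual, conditionally on the past. The same computation gives
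$$\mathbb ES\ge\mathbb E\big[0.88Z+0.12(Z+\tfrac{175}4Y)\big]=\mathbb E\big[S^{(1)}+\tfrac{25}4S^{(2)}\big]\ge0 .$$
The bound on $\mathbb EN$ follows from induction and (5). $\square$

**Proof of Theorem 1.** Take $H=(n/200)^{1.273}$, so that $T(H)=n/2$, and take $\theta=2R^2/n$. Lemma 4(a) gives $S\le R^2$, so (6) forces $N\le n$. Inequality (6) also gives $S\ge-R^2$, so by Lemma 4(a) the final error is at most $R^2/H$. Pad to $n$ steps with steps of size $1$, which do not increase $f$. $\square$

**Proof of Theorem 2.** Use the same $H$ and the random version. Its schedule depends only on $H$ and the coins. By Lemma 4(a), its expected error is at most $\|x_0-x_*\|^2/(2H)$. Markov's inequality gives $\Pr(N\le n)\ge\frac12$. Condition the coins on this event, which at most doubles the expected error, and pad as before. $\square$

If $f$ is strongly convex, take $n=\lceil200(8\kappa)^\tau\rceil$. Then $\|x_n-x_*\|^2\le2\kappa(f(x_n)-f_*)\le R^2/4$, in expectation for the random schedule. Restarting with $R/2$ gives the stated complexity, since $\tau<0.7856$.

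## 4. The lower bound

The notation in this section is independent of Sections 2 and 3.

We construct an adversary that keeps the gradient at an angle of about $30^\circ$ from $x_k-x_*$. Distances then evolve as if the Hessian had an eigenvalue of argument $\pi/6$. Real stepsizes damp such eigenvalues less efficiently than real ones.

Fix a sufficiently small $\varepsilon>0$. All $O(\cdot)$ constants are absolute, and for vectors they bound the norm.

**Proposition 7.** There is $\beta=\beta(\varepsilon)\in(0,\frac12)$ with the following property. Let $r_0>0$, and let $u_0,u_1,\ldots\ge0$ be revealed one at a time. One can construct vectors in a Hilbert space with $\|x_0\|=r_0$ and $x_{k+1}=x_k-u_kp_k$, choosing $p_k$ before $u_k$ is revealed, such that the following hold with $r_k=\|x_k\|$.

(i) $r_{k+1}^2=\big(1-c_ku_k(2-u_k)\big)r_k^2$, where $c_k=\frac34+O(\varepsilon)$.

(ii) For all $i,j$, including an extra index $*$ with $x_*=p_*=0$,
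$$D(i,j):=\tfrac12r_i^2-\tfrac12r_j^2-\langle p_j,x_i-x_j\rangle\ge\beta\big(\|x_i-x_j\|^2+\|p_i-p_j\|^2\big).$$

We prove this in §§4.1–4.4.

### 4.1 Construction

The indices are divided into consecutive *runs*, the first starting at $0$. When a run starts at $s$, take a new copy of $L^2[0,r_s^2]$ in which $x_s$ is the constant function $1$. Make the orthogonal complement of $x_s$ in this copy orthogonal to all earlier copies.

For $k$ in the run, put $\rho_k=r_k^2/4$. Let the function $\omega_k$ be $0$ on $[0,\rho_k]$, be $1$ beyond $(1+\varepsilon^2)\rho_k$, and be linear in between. Let $p_k$ be the projection of $x_k$ onto the line spanned by $\omega_kx_k$:
$$p_k=\gamma_k\omega_kx_k,\qquad\gamma_k=\frac{\int\omega_kx_k^2}{\int\omega_k^2x_k^2}\ge1,\qquad m_k:=x_k-p_k\perp p_k .$$
If $u_k\gamma_k\le1$, the run continues. Otherwise a new run starts at $k+1$.

Orthogonality gives the identity in (i), with $c_k=\|p_k\|^2/r_k^2$. By induction, within a run the radii are nonincreasing, $0\le x_k\le1$ pointwise, and $x_k=1$ on $[0,\rho_k]$.

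Let $e_k$ be the indicator of $[0,\rho_k]$. Then $\|x_k-e_k\|^2=\frac34r_k^2$, and the ramp of $\omega_k$ has length $\varepsilon^2\rho_k$. Hence
$$\gamma_k=1+O(\varepsilon^2),\qquad m_k=e_k+O(\varepsilon)r_k,\qquad c_k=\tfrac34+O(\varepsilon).\tag{10}$$
This proves (i), and shows that all radii are positive. We also have the pointwise bounds $p_k\ge0$ and $m_k\le1-\omega_k$.

We shall use two expressions for $D$:
$$D(i,j)=\tfrac12\|x_i-x_j\|^2+\langle m_j,x_i-x_j\rangle,\tag{11}$$
$$D(i,j)=\tfrac12r_i^2+\big(\tfrac14+O(\varepsilon)\big)r_j^2-\langle p_j,x_i\rangle .\tag{12}$$
To prove (ii) for a pair, it suffices to bound $D(i,j)$ below by a fixed positive multiple of $r_i^2+r_j^2$. By (12), this settles the pairs involving $*$.

### 4.2 Inner products within a run

Let $i\le k$ lie in one run. Normalize $r_i=1$ and put $z=r_k^{2/3}$. We claim that, up to additive errors $O(\varepsilon)r_k$,
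$$\langle x_i,m_k\rangle=\tfrac14z^3,\qquad\langle p_i,m_k\rangle=0,\tag{13}$$
$$\langle x_i,x_k\rangle\le A(z):=\tfrac12(3z^2-z^3),\qquad\langle p_i,x_k\rangle\le\tfrac34z^2 .\tag{14}$$

Equations (13) follow from (10), because $x_i=1$ and $p_i=0$ on $[0,\rho_k]$.

We prove (14) by induction on $k$. It holds for $k=i$. Let $u=u_k\le1$ and $t=(r_{k+1}/r_k)^{2/3}$. By (i),
$$t^3=1-\tfrac32u+\tfrac34u^2+O(\varepsilon u)\ge(1-u/2)^3-O(\varepsilon u).$$
So $t^2\ge1-u+u^2/4-O(\varepsilon u)$. Using $z^3\le z^2\le r_k$, we obtain
$$A(zt)\ge(1-u)A(z)+\tfrac14uz^3-O(\varepsilon u)r_k,\qquad (zt)^2\ge(1-u)z^2-O(\varepsilon u)r_k .$$
Now $x_{k+1}=(1-u)x_k+um_k$. So in either inequality of (14), the excess $E_k$ of the left side over the right satisfies
$$E_{k+1}\le(1-u)E_k+C_1\varepsilon ur_k$$
for an absolute constant $C_1$. Also $r_{k+1}\ge\langle x_{k+1},x_k\rangle/r_k\ge(1-\frac45u)r_k$. Thus the bound $E_k\le5C_1\varepsilon r_k$ is preserved, and it holds initially if $C_1$ is large enough. This proves (14).

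### 4.3 Proof of (ii) within a run

Keep the same notation, with $i<k$. From (12)–(14),
$$D(k,i)\ge\tfrac14(1-z)^2(1+2z)-O(\varepsilon),\qquad D(i,k)\ge\tfrac12(1-z)^2(1+2z)-O(\varepsilon).$$
This settles the case $z\le0.99$.

Suppose $z>0.99$, so $r_k^2>0.97$. Put $U=\sum_{i\le l<k}u_l$. By (i),
$$0.7u_l\le r_l^2-r_{l+1}^2\le1.6u_l .$$
Hence $U<0.043$ and $\rho_l-\rho_{l+1}\le0.4u_l$.

On the set where $\omega_i=1$, we have $p_l\ge x_l\ge0.95x_i$. The squared norm of $x_i$ on this set is $\frac34+O(\varepsilon)$. Therefore
$$0.6U^2\le\|x_i-x_k\|^2\le U^2 .\tag{15}$$

The definition of the ramps gives, for $i\le l\le k$,
$$0\le\omega_k-\omega_l\le\frac{(1+\varepsilon^2)(\rho_l-\rho_k)}{\varepsilon^2\rho_k}.\tag{16}$$
The projection $p$ is a Lipschitz function of $(x,\omega x)$ when both norms lie in $[\frac12,1]$. So $\|p_i-p_k\|=O(U/\varepsilon^2)$. It now suffices to show that $D(i,k)$ and $D(k,i)$ are at least $U^2/20$.

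For $j\in\{i,k\}$ we have $m_j\perp\omega_jx_j$, and $\|\omega_jm_j\|=O(\varepsilon)$ by (10). Consequently
$$\langle m_j,p_l\rangle=\gamma_l\langle m_j,(\omega_l-\omega_j)x_l\rangle+O(\varepsilon)U .$$
Use $m_j\le1-\omega_j$ and $0\le x_l\le1$. For $j=i$,
$$\langle m_i,(\omega_l-\omega_i)x_l\rangle\le\int(\omega_l-\omega_i)\le0.4(1+\varepsilon^2)\sum_{i\le l'<l}u_{l'} .$$
For $j=k$, integrating (16) over the ramp of $\omega_k$ gives
$$\langle m_k,(\omega_k-\omega_l)x_l\rangle\le\int(1-\omega_k)(\omega_k-\omega_l)\le0.2(1+\varepsilon^2)U .$$

Multiply by $u_l$ and sum, using $x_i-x_k=\sum u_lp_l$ and $\sum_{l'<l}u_{l'}u_l\le U^2/2$. For both orders of the pair, the inner product in (11) is at least $-(0.2+O(\varepsilon))U^2$. By (15), the first term of (11) is at least $0.3U^2$. This gives the required bound.

### 4.4 Proof of (ii) across runs

Write $\hat v=v/\|v\|$. Let $v$ and $v'$ belong to an earlier and a later run. Let $s_1<\dots<s_M$ be the starts of the runs after that of $v$, up to and including that of $v'$. The orthogonality in the construction gives
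$$\langle\hat v,\hat v'\rangle=\langle\hat v,\hat x_{s_1}\rangle\langle\hat x_{s_1},\hat x_{s_2}\rangle\cdots\langle\hat x_{s_M},\hat v'\rangle .\tag{17}$$
Call the first $M$ factors *crossing factors*.

To bound the factors, let $i\le k$ lie in one run and put $z=(r_k/r_i)^{2/3}$. If the run ends at $k$, put $y=\|m_k\|/r_{k+1}\in(0,1]$. In that case $u_k>1-O(\varepsilon^2)$, so
$$\hat x_{k+1}=y\,\hat m_k-\sqrt{1-y^2}\,\hat p_k+O(\varepsilon),\qquad\frac{r_{k+1}}{r_i}=\frac{z^{3/2}}{2y}(1+O(\varepsilon)).$$
By (13), (14) and pointwise nonnegativity, the ranges below hold up to additive errors $O(\varepsilon)$.

| Type | Quantity | Range | $K$ |
|---|---|---|---|
| 1 | $\langle\hat x_i,\hat x_k\rangle$ | $[0,\ \frac12\sqrt z(3-z)]$ | $1.008$ |
| 2 | $\langle\hat x_i,\hat p_k\rangle$ | $[0,\ \frac{\sqrt3}2\sqrt z(2-z)]$ | $0.99$ |
| 3 | $-\langle\hat p_i,\hat x_{k+1}\rangle$ | $[0,\ \sqrt z\sqrt{1-y^2}]$ | $0.925$ |
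| 4 | $-\langle\hat x_i,\hat x_{k+1}\rangle$ | $[-\frac12,\ \frac{\sqrt3}2\sqrt z(2-z)\sqrt{1-y^2}-\frac12z^{3/2}y]$ | $0.89$ |

Let $\varrho=r_k/r_i$ for types 1 and 2, and $\varrho=r_{k+1}/r_i$ for types 3 and 4.

**Claim.** A quantity in the table that exceeds $0.51$ is at most $K\varrho^{1/15}$.

*Proof.* The hypothesis bounds $z$, and hence $\varrho$, below by an absolute constant. The $O(\varepsilon)$ errors can therefore be absorbed in the slack of the following bounds. Divide each upper endpoint by $\varrho^{1/15}$.

1. The function $\frac12z^{2/5}(3-z)$ is largest at $z=\frac67$, where it is below $1.0074$.
2. The function $B(z)=\frac{\sqrt3}2z^{2/5}(2-z)$ increases to its maximum at $z=\frac47$, where it is below $0.9891$.
3. We have $z^{2/5}\le1$. The function $\sqrt{1-y^2}\,(2y)^{1/15}$ is largest at $y=\frac14$, where it is below $0.9246$.
4. If $z\le0.4$, the quotient is at most $0.9246\,B(0.4)<0.9246\cdot0.9605<0.889$. If $z\ge0.4$, then $z/(\sqrt3(2-z))\ge\frac2{15}$, so the quotient is at most $B(z)\,e^{-y^2/2-2y/15}(2y)^{1/15}$. The factor involving $y$ is largest at $y=\frac15$, where it is below $0.898$. Finally, $0.9891\cdot0.898<0.889$. $\square$

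Now let $i$ and $j$ lie in different runs, and put $\chi=\langle\hat p_j,\hat x_i\rangle$. By (12),
$$D(i,j)=\tfrac12r_i^2+\tfrac14r_j^2-\tfrac{\sqrt3}2\chi\,r_ir_j+O(\varepsilon)(r_i^2+r_j^2).$$
If $\chi\le0.51$ we are done, because $\frac12r_i^2+\frac14r_j^2\ge r_ir_j/\sqrt2$.

Otherwise every factor in (17) has absolute value above $0.51$. By the table, the crossing factors are then negative and the last factor is positive. So $M$ is even, and in particular $M\ge2$. Apply the Claim to each factor. The radius ratios telescope.

If $i>j$, the types are $3,4,\dots,4,1$, with at least one 4. Hence $\chi\le0.925\cdot0.89\cdot1.008\,(r_i/r_j)^{1/15}$, and
$$\tfrac{\sqrt3}2\chi\,r_ir_j\le0.719\,r_i^{16/15}r_j^{14/15}.$$
Weighted AM–GM gives
$$\tfrac12r_i^2+\tfrac14r_j^2\ge\big(\tfrac{15}{16}\big)^{8/15}\big(\tfrac{15}{28}\big)^{7/15}r_i^{16/15}r_j^{14/15}\ge0.722\,r_i^{16/15}r_j^{14/15}.$$

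If $i<j$, the types are $4,\dots,4,2$, with at least two 4s. Hence $\chi\le0.89^2\cdot0.99\,(r_j/r_i)^{1/15}$, and
$$\tfrac{\sqrt3}2\chi\,r_ir_j\le0.680\,r_i^{14/15}r_j^{16/15}.$$
This time AM–GM gives
$$\tfrac12r_i^2+\tfrac14r_j^2\ge\big(\tfrac{15}{14}\big)^{7/15}\big(\tfrac{15}{32}\big)^{8/15}r_i^{14/15}r_j^{16/15}\ge0.689\,r_i^{14/15}r_j^{16/15}.$$

In both cases a fixed fraction of $\frac12r_i^2+\frac14r_j^2$ remains. This completes the proof of Proposition 7. $\square$

### 4.5 Proof of Theorem 3

**Averaging over scales.** Choose constants $c_\pm=\frac34+O(\varepsilon)$ with $c_-\le c_k\le c_+$ always. Put
$$\phi(u)=1-2c_+u+c_-u^2>0 .$$
Then $r_{k+1}^2\ge\phi(u_k)r_k^2$. Let $J=\int_0^\infty\log\phi(u)\,u^{-1-\alpha}\,du$.

At $\varepsilon=0$ we have $\phi(u)=|1+wu|^2$, with $w=\frac{\sqrt3}2e^{5\pi\mathrm i/6}$. The standard integral
$$\int_0^\infty\log(1+wu)\,u^{-1-\alpha}\,du=\frac{\pi w^\alpha}{\alpha\sin\pi\alpha}\qquad(|\arg w|<\pi)$$
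shows that $J$ then has the sign of $\cos(5\pi\alpha/6)$. This is positive because $\alpha<3/5$. By continuity, we can fix $\varepsilon>0$ so small that $J>0$. From now on, constants depend only on $\alpha$.

Put $\mu_0=\beta^2/4$, $a=\mu/\beta$ and $b=\beta/2$, so that $a\le b/2$. We claim that
$$\int_a^b\log\phi(h\lambda)\,\lambda^{-1-\alpha}\,d\lambda\ge-C_2\qquad\text{for all }h\ge0.\tag{18}$$

The function $\log\phi$ is negative on an interval $(0,u_*)$ and positive beyond it. If $h=0$ or $ha\ge u_*$, the integral is nonnegative. Otherwise the integral over $(0,a)$ is nonpositive, so the integral over $(a,\infty)$ is at least $Jh^\alpha$. Since $\phi(u)\le(1+u)^2$, the integral over $(b,\infty)$ is at most $C_3(1+\log(1+h))$. The difference is bounded below uniformly in $h$, which proves (18).

Normalize $\lambda^{-1-\alpha}d\lambda$ to a probability measure $\nu$ on $[a,b]$. The normalizing mass is of order $\mu^{-\alpha}$, so
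$$\int\log\phi(h\lambda)\,d\nu(\lambda)\ge-C\mu^\alpha\qquad\text{for all }h\ge0.\tag{19}$$
The integrands are Lipschitz on $[a,b]$ uniformly in $h$, because $u\phi'(u)/\phi(u)$ is bounded. After doubling $C$, we may therefore take $\nu$ finitely supported.

**The adversary.** For each $\lambda$ in the support of $\nu$, run Proposition 7 in a separate space, with $r_0^2=\nu(\{\lambda\})$ and $u_k=\lambda h_k$. Give the rule the data
$$X_k=\bigoplus_\lambda x_k^\lambda,\qquad G_k=\bigoplus_\lambda\lambda p_k^\lambda,\qquad f_k=\tfrac12\sum_\lambda\lambda\|x_k^\lambda\|^2 .$$
Then $\|X_0\|=1$ and $X_{k+1}=X_k-h_kG_k$, and each answer is fixed before $h_k$ is chosen. All these vectors lie in the span of $X_0,G_0,\dots,G_n$. Gram–Schmidt embeds them isometrically in $\mathbb R^{n+2}$ as they appear.

**Consistency.** Add the triple $(X_*,G_*,f_*)=(0,0,0)$. By Proposition 7(ii) and $\mu/\beta\le\lambda\le\beta/2$,
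$$f_i-f_j-\langle G_j,X_i-X_j\rangle\ge\mu\|\Delta X\|^2+2\|\Delta G\|^2,$$
where $\Delta X=X_i-X_j$ and $\Delta G=G_i-G_j$. Subtract the values and gradients of $\frac\mu2\|X\|^2$ from the data. The new left side is at least
$$\tfrac\mu2\|\Delta X\|^2+2\|\Delta G\|^2\ge\|\Delta G-\mu\Delta X\|^2,$$
since $\mu\le\frac14$. This is (1) with $L=\frac12$.

Interpolate, and add back $\frac\mu2\|X\|^2$. The result is a single $1$-smooth, $\mu$-strongly convex function with minimizer $0$. The rule is deterministic, so on this function it generates exactly $X_0,\dots,X_n$.

Finally, Jensen's inequality and (19) give
$$\|X_k\|^2\ge\int\prod_{l<k}\phi(h_l\lambda)\,d\nu(\lambda)\ge\exp(-Ck\mu^\alpha).\qquad\square$$

## 5. What remains open

The gain over the silver exponent is numerically small, and neither $1.273$ nor $5/3$ has been optimized. The theorems establish strict separations but do not determine the optimal adaptive exponent. Theorems 1 and 2 use a prescribed horizon. Theorem 3 does not cover random rules, negative steps, or line searches that evaluate $f$ away from the iterates.
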